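\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ai}{Ai}

\begin{document}

\title[Generic convex bodies in three dimensions]{The inverse spectral problem for generic convex bodies in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
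We prove that a Baire generic smooth strictly convex body in $\R^3$ is determined up to congruence by its Dirichlet eigenvalues, among all bounded open sets with smooth boundary. Neither symmetry nor analyticity is assumed. The proof treats a corrugation of the boundary as a scatterer and uses holomorphic Fredholm families to isolate its double scattering term in the wave trace.
\end{abstract}

\maketitle

\section{Introduction}
We consider the recovery of a solid body from its frequencies of vibration. By a \emph{domain} we mean a bounded open set $\Omega\subset\R^3$ with smooth boundary $\Sigma$. Its Dirichlet eigenvalues $\om_p^2$ are given by
\[
-\Delta_{\R^3}U_p=\om_p^2U_p\ \hbox{ in }\Omega,\qquad U_p=0\ \hbox{ on }\Sigma,
\]
where the $U_p$ form a real orthonormal basis of $L^2(\Omega)$. Two domains are \emph{isospectral} if their eigenvalues agree, with multiplicity.

\subsection{Inverse problems and related results}
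Kac's problem \cite{Kac} asks whether isospectral domains are congruent. There are counterexamples with corners in the plane \cite{GWW}, and convex ones in dimensions four and higher \cite{GW}. Balls are determined by their spectrum, by the isoperimetric inequality.

Most other positive results are planar. They include compactness of isospectral sets \cite{M83,OPS}, determination within a class of analytic domains with a symmetry \cite{Z09}, rigidity of symmetric domains near the disc \cite{DKW}, and determination of ellipses of small eccentricity \cite{HZ22}.

In higher dimensions, the closest result is due to Hezari and Zelditch \cite{HZ10}. It concerns real analytic domains with all the reflection symmetries of an ellipsoid, a fixed axis length and some non-degeneracy conditions, and determines them within that class. We know of no published result that determines a three-dimensional domain without symmetries among all smooth domains. See the surveys \cite{DH,Z04} for more background.

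\subsection{Main results}
We give the set of domains the $C^\infty$ topology, in which the neighbours of $\Omega$ are bounded by small normal graphs over $\Sigma$. It is a second countable Baire space. Principal curvatures are signed so that they are positive for a ball.

\begin{definition}
A domain is admissible if its boundary is connected and has at least one positive principal curvature at every point.
\end{definition}

Admissible domains form an open set. It contains the open set of strictly convex bodies, by which we mean bodies with positive principal curvatures.

\begin{theorem}[Generic uniqueness]\label{main}
There is a dense $G_\delta$ subset $\mathscr V$ of the set of admissible domains with the following property. If $\Omega\in\mathscr V$ and a domain $\wt\Omega\subset\R^3$ is isospectral to $\Omega$, then $\wt\Omega$ is congruent to $\Omega$.
\end{theorem}

\begin{remark}
No convexity, genericity or topological condition is imposed on $\wt\Omega$. The theorem does not assert that every convex body is determined. Dimension three is used in Lemma~\ref{upper} and in Section~\ref{sec:proof}.
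\end{remark}

Part of our argument resembles the method of Lai and Zhou \cite{LZ} for inverse source problems in transport, which follows Stefanov and Uhlmann \cite{SU}. They multiply the scattering operator by a complex coupling constant, obtain a holomorphic Fredholm family, and study the square of the product of scattering and propagation through its kernel along trajectories.

Here the scatterer is a normal displacement $n$ of the boundary, and the propagator is the Dirichlet-to-Neumann map $\cN$ of the wave equation. For short positive times the trace of $n\cN$ is smooth, whereas the trace of its square detects pairs of points joined by a chord. Holomorphic Fredholm families control the remaining terms (Lemma~\ref{variation} and Appendix~\ref{appA}).

Unlike in \cite{LZ}, the Fredholm alternative does not by itself yield genericity, because the competing domain is unknown. We use a counting argument instead. We corrugate $\Sigma$ by one wave packet that interacts with $N$ others. The heat invariants bound the $L^2$ norm of the competitor's corrugation. With this norm it can produce the $N$ interactions only if one point of its phase space takes part in many of them. This determines the lengths of short chords as a function of their angle, and then the surface.

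Section~\ref{sec:forward} computes the response of the spectrum to a corrugation. Section~\ref{sec:inverse} contains the counting argument and the proof of Theorem~\ref{main}. Two analytic ingredients are proved in the appendices.

\section{The forward problem}\label{sec:forward}

\subsection{Notations}
Let $\nu$ be the outer normal, $\II$ the second fundamental form, $H$ its trace, and $\Delta\ge0$ the Laplacian of $\Sigma$. For a unit tangent vector $z=(y,\theta)$ put
\[
\kappa(z)=\II(\theta,\theta),\qquad \kappa'(z)=\nabla\II(\theta,\theta,\theta).
\]
For nearby $x,y\in\Sigma$ we write $x=\exp_y(dw)$ with $|w|=1$, $d\ge0$. Unlabelled norms are $L^2$ norms, and $C_*$ denotes absolute constants. Objects attached to a second domain carry a tilde.

A \emph{chart} with centre $\Sigma_0$ consists of the domains bounded by normal graphs over $\Sigma_0$ of smooth functions with $C^4$ norm less than $\varepsilon_0$. We take $\varepsilon_0$ so small that normals and metrics are within one percent of those of $\Sigma_0$. Analytic surfaces are dense, so countably many charts with real analytic centres cover all domains. We fix such charts and call them \emph{basic}.

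Let $\cN(t,x,y)$ be the kernel of the forward Dirichlet-to-Neumann map for the wave equation. It is supported in $t\ge|x-y|$, and with $e_p=\p_\nu U_p$,
\[
\cN(t,x,y)=-\sum_p\frac{\sin t\om_p}{\om_p}\,e_p(x)e_p(y),\qquad t>0.
\]
For $\phi\in C_c^\infty(0,\infty)$ and $k\ge1$, set $\hat\phi(\zeta)=\int e^{-it\zeta}\phi\,dt$ and
\[
W_{\phi,k}=-2\sum_p\int\phi(t)e^{-ikt}\frac{\cos t\om_p}{t}\,dt,\qquad
\Theta_{\phi,k}(x)=\int\phi(t)e^{-ikt}\cN(t,x,x)\,dt.
\]
The number $W_{\phi,k}$ is a spectral invariant.

\subsection{Preliminary results}
\begin{lemma}\label{heat}
For each $j\ge2$ there is a spectral invariant $E_j$ such that, uniformly in a chart,
\begin{equation}\label{Ej}
|E_j-\langle\Delta^jH,H\rangle|+\big|E_j-\|\nabla^j\II\|^2\big|\le C_j(1+\|\II\|_{H^{j-1}}^2).
\end{equation}
If $u,v$ are the graph functions of isospectral domains in two fixed charts, then $\|v\|_{H^j}\le C_j(1+\|u\|_{H^j})$ for all $j\geq 0$.
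\end{lemma}
\begin{proof}
The coefficient of $t^j$ in the heat trace is the integral over $\Sigma$ of a universal combination of complete contractions of tensors $\nabla^a\II$ \cite{Gil}. Its weight is $2j+2$, where $\nabla^a\II$ has weight $a+1$. The number of indices is even, so the number of factors is even.

By the Codazzi and Gauss equations, $\nabla^a\II$ is totally symmetric up to terms with two more factors. After integration by parts, each quadratic term therefore becomes $\pm\langle\Delta^jH,H\rangle$ plus terms with at least four factors. The latter contain at most $2j-2$ derivatives, and we can arrange that no factor has more than $j-1$. The Gagliardo--Nirenberg inequalities bound them by the right side of \eqref{Ej}.

Evaluating on the product of a plane domain and a circle shows that the coefficient of $\langle\Delta^jH,H\rangle$ is a non-zero multiple of the corresponding planar coefficient. That coefficient does not vanish \cite{M83,OPS}, and we divide by it to define $E_j$.

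By the Moser estimates, $1+\|\II\|_{H^j}$ is comparable with $1+\|u\|_{H^{j+2}}$ in a chart. The last assertion follows by induction.
\end{proof}

Let $\Omega_\tau$ be bounded by the normal graph of $\tau n$ over $\Sigma$, and define the quadratic form
\[
\cQ_{\phi,k}(n)=\p_\tau^2W_{\phi,k}(\Omega_\tau)|_{\tau=0}.
\]
The identities in the next lemma are versions of the Hadamard formulas; compare \cite{GS}.

\begin{lemma}\label{variation}
Let $\Omega$ range over a chart, let $\|n\|_{C^2}$ be small and $0\le\tau\le1$. Then
\begin{equation}\label{third}
|\p_\tau^lW_{\phi,k}(\Omega_\tau)|\le Ck^{C_*}\|n\|_{C^2}^l,\qquad 0\le l\le3.
\end{equation}
If $V_\tau$ is the normal velocity, then $\p_\tau W_{\phi,k}=\int_{\Sigma_\tau}V_\tau\Theta_{\phi,k}$. With $*$ denoting convolution in $t$,
\begin{equation}\label{second}
\cQ_{\phi,k}(n)=-\int_\Sigma Hn^2\Theta_{\phi,k}-\int\phi(t)e^{-ikt}\Tr(n\cN*n\cN)(t)\,dt.
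\end{equation}
\end{lemma}
\begin{proof}
Put $\phi_*=t^{-10}\phi$. Fourier inversion gives
\begin{equation}\label{inversion}
W_{\phi,k}=\frac1{2\pi}\int_{\im\om=-1}\hat\phi_*(k-\om)\sum_p(i\p_\om)^{10}\log(\om_p^2-\om^2)\,d\om .
\end{equation}
The sum is a combination of traces of resolvent powers of order between five and ten.

Pull back $-\Delta_{\R^3}$ by $\mathrm{Id}+\tau Y$, where $Y$ extends $n\nu$ and $\|Y\|_{C^2}\le C\|n\|_{C^2}$. This gives a holomorphic Fredholm family $A_\tau-\om^2:H^2\cap H^1_0\to L^2$. For real $\tau$ its inverse has norm $O(|\om|^2)$. By a Neumann series this persists within complex distance $c|\om|^{-2}\|n\|_{C^2}^{-1}$ of $[0,1]$. The inclusion $H^2\subset L^2$ is Hilbert--Schmidt, so the traces are holomorphic and $O(|\om|^{C_*})$ there. Cauchy's estimates give \eqref{third}.

The first variation follows from Hadamard's formula $\p_\tau\om_p^2=-\int V_\tau e_p^2$. Identify $\Sigma_\tau$ with $\Sigma$ and let $\rho_\tau$ be the ratio of area elements. Let $N_\tau$ be $\rho_\tau$ times the Dirichlet-to-Neumann map at frequency $\om$. The $\tau$ derivative of the sum in \eqref{inversion} is then $\Tr(V_\tau\rho_\tau^{-1}(i\p_\om)^{10}N_\tau)$, and $V_\tau\rho_\tau^{-1}=n-\tau Hn^2+O(\tau^2)$. Differentiating Green's formula at $\tau=0$ gives
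\[
\int_\Sigma g\,\dot Nf=\int_\Sigma n\,(\nabla f\cdot\nabla g-\om^2fg-N_0f\,N_0g).
\]
The operator $\p_\om^{10}$ annihilates the first two terms, and \eqref{second} follows.
\end{proof}

Rellich's identity gives $\int_\Sigma(x\cdot\nu)\cN(t,x,x)=2\p_t\sum\cos t\om_p$. Integrating by parts $P$ times, we obtain
\begin{equation}\label{WTheta}
|W_{\phi,k}|\le C\sum_{l<P}\sup|\Theta_{(\phi/t)^{(l)},k}|+Ck^{C_*-P}.
\end{equation}

We shall use the Melrose--Sjöstrand theorem \cite{MS} in the following form. For $t>0$, a covector $\om\,dt+\xi\cdot dx+\eta\cdot dy$ belongs to the wave front set of $\cN$ only if $\om\ne0$ and there is a generalized ray of length $t$ from $y$ to $x$ with tangential velocities $\eta/\om$ and $-\xi/\om$ at its ends.

\begin{lemma}\label{rays}
For each domain there is $t_\Omega>0$ such that every generalized ray of length $0<t\le t_\Omega$ from $y\in\Sigma$ to $x=\exp_y(dw)$, with initial tangential velocity $\eta$, satisfies
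\[
d=t+O(t^3),\qquad\eta=w+O(t^2),\qquad|\eta|\ge1-\tfrac18\kappa(y,w)_+^2t^2-O(t^3).
\]
\end{lemma}
\begin{proof}
Let $\delta$ be the distance to $\Sigma$ along the ray. The function $|\dot\delta|$ is uniformly Lipschitz, and it vanishes where $\delta$ is largest. Thus $\dot\delta=O(t)$ and $\delta=O(t^2)$. The projection of the ray to $\Sigma$ is $C^{1,1}$, with speed $1+O(t^2)$ and covariant acceleration $O(\delta+|\dot\delta|)=O(t)$. This proves the first two claims.

If $\dot\delta(0)>0$, then $\ddot\delta=-\kappa(y,w)+O(t)$ on the first chord, whose length is at most $t$. Hence $\dot\delta(0)\le\frac12\kappa_+t+O(t^2)$. Finally, $|\eta|^2=1-\dot\delta(0)^2$.
\end{proof}

In particular $\Theta_{\phi,k}$ and $W_{\phi,k}$ are $O(k^{-\infty})$ for a fixed domain if $\supp\phi\subset(0,t_\Omega)$. Now take $0<4\ell<t_\Omega$ small and $\chi_\ell\in C_c^\infty(\ell/8,4\ell)$ equal to one on $[\ell/4,3\ell]$. Put
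\[
M_\om(x,y)=\int e^{-i\om t}\chi_\ell(t)\cN(t,x,y)\,dt,\qquad
K(x,y)=\frac1{2\pi}\int_\R\hat\phi(k-\om)M_\om(x,y)^2\,d\om .
\]

\begin{lemma}\label{kernel}
For a fixed domain and $\supp\phi\subset[1.9\ell,2.1\ell]$,
\[
\cQ_{\phi,k}(n)=-\iint K(x,y)n(x)n(y)+O(k^{-\infty})\|n\|_{H^1}^2 .
\]
The kernel $K$ is $O(k^{-\infty})$ outside $0.9\ell\le d\le1.1\ell$, and its operator norm on $L^2$ is $O(k^{21/5})$.
\end{lemma}
\begin{proof}
In the part of \eqref{second} omitted from $K$, one factor has time at most $\ell/4$, so that $|x-y|\le\ell/4$. The other has time at least $1.6\ell$ and is smooth there by Lemma~\ref{rays}. The Dirichlet-to-Neumann map sends $H^{1/2}$ to $H^{-1/2}$ with polynomial bounds on $\im\om=-1$, which gives the stated error. The localization of $K$ also follows from Lemma~\ref{rays}.

Let $B_l$ be the map $U\mapsto\p_\nu U$ on the span of the $U_p$ with $l-1\le\om_p<l$. There $\|(\Delta_{\R^3}+l^2)U\|\le Cl\|U\|$, so Rellich's identity gives $\|B_l\|\le Cl$. Elliptic regularity gives $\|B_l\|_{L^2\to H^s}\le C_sl^{s+2}$. By interpolation, $\|B_l\|_{L^2\to L^\infty}\le Cl^{21/10}$.

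The coefficient of $e_p\otimes e_p$ in $M_\om$ is $O(\om_p^{-1}\langle\om_p-|\om|\rangle^{-\infty})$. Therefore $\sup_x\|M_\om(x,\cdot)\|\le C\langle\om\rangle^{21/10}$, and Schur's test gives the bound for $K$.
\end{proof}

In directions of positive curvature we need a sharper description. It is proved in Appendix~\ref{appB}.

\begin{proposition}\label{gliding}
Fix a domain and $\kappa_*>0$. The following statements hold locally in $(y,w)$, for $\kappa(y,w)\ge\kappa_*$ and small $d$.
\begin{enumerate}
\item For each $m\ge1$ there is a unique short billiard path with $m$ chords from $y$ to $x$. Its length is
\[
L_m=d-m^{-2}d^3\Lambda(y,w,d,m^{-2}d^2),
\]
where $\Lambda$ is smooth up to $d=0$ and independent of $m$.
\item For small fixed $\ell$, $0.8\ell\le d\le1.2\ell$ and $\om\to+\infty$,
\begin{equation}\label{Mom}
M_\om=\om^2\sum_{m\ge1}m^{-2}b_me^{-i\om L_m}+\om^{3/2}\sum_{1\le p\le C\om^{1/4}}b'_pe^{-i\om S_p}+O(\om^{-\infty}).
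\end{equation}
The $b_m(x,y,\om)$ form a bounded set of symbols of order zero, and $b_1$ is elliptic. As functions of $(x,y)$, the $b'_p$ and $\om^{1/2}(S_p-d)$ are bounded in $C^\infty$, and $S_p$ is real.
\end{enumerate}
\end{proposition}

Set $L_\infty=d$. For $m,m'\in\mathbb N\cup\{\infty\}$ let
\[
\Phi=\Phi^{mm'}=\tfrac12(L_m+L_{m'}),\qquad\sigma=\tfrac12(m^{-2}+m'^{-2}).
\]
Since $L_1=|x-y|$, part (1) gives
\begin{equation}\label{Phi}
\Phi-d=\sigma(|x-y|-d)+O(d^5)=-\tfrac1{24}\sigma\kappa(y,w)^2d^3+O(d^4).
\end{equation}
In particular $-\p_y\Phi=w+O(d^2)$. Given $z=(y,\theta)$ with $\kappa(z)>0$ and small $\ell$, there is thus a unique $x$ such that $\Phi=\ell$ and $-\p_y\Phi$ is a positive multiple of $\theta$. We call this multiple $F_z^{mm'}(\ell)$.

By the implicit function theorem, $F_z^{mm'}(\ell)$ is locally a smooth function of $(z,\ell,m^{-2}\ell^2,m'^{-2}\ell^2)$. The function $F_z=F_z^{11}$ is the cosine of the angle between $\theta$ and the chord of length $\ell$ in the normal section through $\theta$. With \eqref{Phi} this gives
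\begin{equation}\label{F3}
F_z^{mm'}(\ell)=1-\sigma\left(\tfrac18\kappa^2\ell^2+\tfrac1{12}\kappa\kappa'\ell^3\right)+O(\ell^4).
\end{equation}
Write $\Sigma$ as the inward graph of a function $h$ over $T_y\Sigma$, with homogeneous Taylor terms $h_2,h_3,\dots$. The next bound is also proved in Appendix~\ref{appB}.

\begin{lemma}\label{jets}
Let $j\ge6$ and $\kappa(z)\ge\kappa_*$. Then
\[
|\p_\ell^jF_z^{mm'}(0)|\le C(1+|h_{j-1}|+|h_j|),
\]
where $C$ depends only on $j$, $\kappa_*$ and a bound for $h_2,\dots,h_{j-2}$.
\end{lemma}

\subsection{The response to a corrugation}
A competitor may be rough at frequencies below those of our corrugation. The next proposition, proved in Appendix~\ref{appA}, shows that this roughness is inaudible at short times. Fix $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ near zero.

\begin{proposition}\label{smoothing}
There is an absolute constant $r_0$, and for each basic chart a number $t_1>0$, with the following property. Let $v_\la$, $\la\to\infty$, be graph functions in this chart that are bounded in $H^{r_0}$. Let $\supp\phi\subset(0,t_1)$, $\la/2\le k\le\la$ and $P>0$. If $c_1>0$ is small enough, then the domain bounded by the graph of $\chi(\Delta_{\Sigma_0}/(c_1\la)^2)v_\la$ satisfies
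\[
|W_{\phi,k}|+\sup|\Theta_{\phi,k}|=O(\la^{-P}).
\]
\end{proposition}

Given finitely many $\phi_i$ and $k_i\in[\frac12,1]$, we abbreviate $\cQ_i=\cQ_{\phi_i,k_i\la}$.

\begin{proposition}\label{response}
Let $r$ be an integer larger than an absolute constant. Let $f_\la\in C^\infty(\Sigma)$ be real, with $\|f_\la\|_{H^j}=O(\la^j)$ for all $j\ge0$. Let $\Omega_\la$ be bounded by the graph of $\la^{-r}f_\la+O_{C^\infty}(\la^{-\infty})$. Suppose that $\Omega_\la$ is isospectral to $\wt\Omega_\la$, that the $\wt\Omega_\la$ lie in one basic chart, and that $\supp\phi_i\subset(0,\min(t_\Omega,t_1))$. Then there are real $g_\la\in C^\infty(\wt\Sigma_\la)$ such that:
\begin{enumerate}
\item $\wt\cQ_i(g_\la)=\cQ_i(f_\la)+O(1)$, the forms being those of $\wt\Omega_\la$ and $\Omega$;
\item $\|g_\la\|_{H^j}=O(\la^j)$ for $j\ge-1$;
\item for every real polynomial $P(s)$ divisible by $s^{r+1}$,
\[
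\|P(\la^{-2}\wt\Delta)g_\la\|\le2\|P(\la^{-2}\Delta)f_\la\|+O(\la^{-1}).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{heat}, the graph function $v$ of $\wt\Omega_\la$ satisfies
\begin{equation}\label{family}
\|v\|_{H^j}\le C_j(1+\la^{j-r}).
\end{equation}
Let $X=\chi(\Delta_{\Sigma_0}/(c_1\la)^2)$, with $c_1$ chosen so that Proposition~\ref{smoothing} gives errors $O(\la^{-3r})$. The function $v^\sharp=\la^r(1-X)v$ is $O(\la^j)$ in $H^j$ for $j\ge-1$.

Write the graph of $Xv$ as the normal graph of $-\la^{-r}g_\la$ over $\wt\Sigma_\la$, and put $\gamma=\wt\nu\cdot\nu_{\Sigma_0}$. The implicit function theorem gives $g_\la=\gamma v^\sharp$ up to a quadratic error, which is $O(\la^{j+C_*-r})$ in $H^j$. This proves (2).

Consider the family $\wt\Omega_\tau$ that joins $\wt\Omega_\la$ to the smoothed domain. At $\tau=1$, both $W$ and $\p_\tau W$ are $O(\la^{-3r})$. Taylor's formula and \eqref{third} give
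\[
W(\wt\Omega_\la)=\tfrac12\la^{-2r}\wt\cQ_i(g_\la)+O(\la^{C_*-3r}).
\]
At the fixed domain $\Omega$, both $W$ and $\Theta$ are $O(\la^{-\infty})$, so
\[
W(\Omega_\la)=\tfrac12\la^{-2r}\cQ_i(f_\la)+O(\la^{C_*-3r}).
\]
The left sides are equal, which proves (1).

For (3), let $D_q$ be the contraction of $(-1)^q\nabla_{\Sigma_0}^{2q}$ with $q$ copies of the inverse metric of $\wt\Sigma_\la$. The principal part of $\wt H$ is $\gamma D_1v$. For $q\ge r$, the Moser estimates and \eqref{family} give, in $L^2$,
\[
\wt\Delta^q\wt H=\gamma D_{q+1}v+O(\la^{2q+1-r}),\qquad
\wt\Delta^{q+1}g_\la=\gamma D_{q+1}v^\sharp+O(\la^{2q+1}).
\]
The operators $X$ are uniformly pseudodifferential of order zero, and the coefficients of $\gamma D_{q+1}$ are bounded in $C^{r-3}$. Thus $\|[X,\gamma D_{q+1}]v\|\le C\|v\|_{H^{2q+1}}$. Writing $P(s)=sP_1(s)$, we obtain
\[
P(\la^{-2}\wt\Delta)g_\la=(1-X)\la^{r-2}P_1(\la^{-2}\wt\Delta)\wt H+O(\la^{-1}).
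\]
In the same way,
\[
P(\la^{-2}\Delta)f_\la=\la^{r-2}P_1(\la^{-2}\Delta_{\Sigma_\la})H_{\Sigma_\la}+O(\la^{-1}).
\]
By \eqref{Ej} and \eqref{family}, the squared norms of $\la^{r-2}P_1(\la^{-2}\Delta)H$ on $\Sigma_\la$ and on $\wt\Sigma_\la$ differ by $O(\la^{-2})$. This proves (3).
\end{proof}

\section{Inverse spectral problem}\label{sec:inverse}
We first show that, generically, a competitor reproduces every function $F_z$. We then pass from these functions to the surface.

\begin{definition}
The domain $\wt\Omega$ matches $\Omega$ if, for every $z$ with $\kappa(z)>0$ and every $j$, there are $\tilde z$ with $\tilde\kappa(\tilde z)>0$ and $m,m'\in\mathbb N\cup\{\infty\}$ such that
\begin{equation}\label{match}
\wt F_{\tilde z}^{mm'}(\ell)=F_z(\ell)+O(\ell^{j+1}).
\end{equation}
\end{definition}

\subsection{Analysis of the double scattering term}
Suppose that matching fails at $z=(y,\theta)$ and order $j$, and put $\kappa_0=\kappa(z)$. Then there is $\ell_0>0$ such that
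\begin{equation}\label{zeros}
\wt F_{\tilde z}^{mm'}-\rho F_z\ \hbox{ has at most $j$ zeros in }(0,\ell_0]
\end{equation}
for all $m,m'$, all $\rho\in\R$, and all $\tilde z$ with $\tilde\kappa(\tilde z)\ge\kappa_0/10$. Otherwise there would be a sequence of such functions with $j+1$ zeros tending to zero. Then $\rho\to1$, and Rolle's theorem and compactness would give \eqref{match}.

Fix $\ell<\ell_0/4$, small in terms of the two domains and $\kappa_0$. For any $N$, choose distinct $\ell_1,\dots,\ell_N$ within $\ell^2$ of $\ell$ such that
\begin{equation}\label{ki}
2k_i:=1/F_z(\ell_i)=1+\tfrac18\kappa_0^2\ell^2+O(\ell^3)
\end{equation}
is rational. Take windows $0\le\phi_i\le1$ from a fixed countable family, equal to one near $2\ell_i$ and supported very close to it. Choose a rational $\eta$ between $\kappa_0^2\ell^2/30$ and $\kappa_0^2\ell^2/20$.

A \emph{packet} at $(x_0,\xi)$ is the function $(\la/\pi)^{1/2}e^{i\la\xi\cdot x-\la|x|^2/2}$ in normal coordinates at $x_0$, multiplied by a fixed cutoff.

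\begin{lemma}\label{lower}
There are $c>0$, independent of $N$ and of the windows, packets $\psi_0,\dots,\psi_N$ on $\Sigma$ with $0<|\xi_i|<1+\eta$, and signs $s_i=s_i(\la)$, such that
\[
f_\la=\re\psi_0+N^{-1/2}\sum_{i=1}^Ns_i\re\psi_i
\]
satisfies $\|f_\la\|\to1$ and $\sum_i|\cQ_i(f_\la)|\ge c\sqrt N\la^3$ for large $\la$.
\end{lemma}
\begin{proof}
Let $x_i$ be the end of the chord of length $\ell_i$ in the normal section through $z$. By \eqref{ki}, $2k_i\p_yL_1(x_i,y)=-\theta$ for all $i$. Place $\psi_0$ at $(y,-\theta)$ and $\psi_i$ at $(x_i,\xi_i)$, with $\xi_i=2k_i\p_xL_1(x_i,y)$. Then $|\xi_i|=1+O(\ell^3)<1+\eta$. The base points are distinct, so $\|f_\la\|\to1$.

Compute the bilinear form $\cQ_i(\re\psi_0,\re\psi_i)$ from Lemma~\ref{kernel} and \eqref{Mom}. By \eqref{Phi}, the phase is stationary only for $m=m'=1$ and the unconjugated packets; all other terms are uniformly non-stationary. The stationary term is a Gaussian integral in four variables with non-vanishing amplitude. Its size is $\la^4\cdot\la\cdot\la^{-2}$, and its constant is bounded below uniformly for $|\ell_i-\ell|\le\ell^2$.

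The average of $s_i\cQ_i(f_\la)$ over all signs is $2N^{-1/2}\cQ_i(\re\psi_0,\re\psi_i)$. Hence the average of $\sum_i|\cQ_i(f_\la)|$ is at least $c\sqrt N\la^3$.
\end{proof}

Let $\Pi_\la$ be the spectral projection of $\wt\Delta^{1/2}$ to $[(1+\eta)\la,\infty)$.

\begin{lemma}\label{upper}
There is an integer $C_0\geq1$, independent of $N$, with the following property. If the windows are narrow enough, there is $\la_0$ such that
\begin{equation}\label{star}
\sum_{i=1}^N|\wt\cQ_i(g)|\le C_0\la^3\|g\|^2+\la^{9/2}\|\Pi_\la g\|^2+\|g\|_{H^1}^2
\end{equation}
for all $\la\ge\la_0$ and all real $g\in C^\infty(\wt\Sigma)$.
\end{lemma}
\begin{proof}
Let $K_i$ be the kernels of Lemma~\ref{kernel} for $\wt\Omega$, cut off to $0.8\ell\le d\le1.2\ell$. Take a smooth symmetric cutoff $\zeta(x,y)$, supported where $\tilde\kappa(y,w)\ge\kappa_0/8$ and equal to one where $\tilde\kappa(y,w)\ge\kappa_0/4$. Fix $M\ge4\max\tilde\kappa/\kappa_0$, and expand $\zeta K_i$ by \eqref{Mom}. Let $K_i'$ collect the terms in which at least one factor has index $m\le M$ in the first sum, and put $K_i''=K_i-K_i'$.

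\emph{The terms $K_i''$.} For $(1-\zeta)K_i$ we use Lemma~\ref{rays}, and for the other terms we use \eqref{Phi}. In both cases, the two tangential velocities at either end point have length at least $1-\kappa_0^2\ell^2/80$, and their directions differ by $O(\ell^2)$. By \eqref{ki}, the semiclassical wave front set of $K_i''$ at scale $\la$ lies over $|\xi|\ge1+\kappa_0^2\ell^2/10$ in each variable. We may therefore replace $g$ by $\Pi_\la g$ on both sides, with error $O(\la^{-\infty})\|g\|^2$. Since $K_i'=O(\la^4)$ pointwise, the norm of $K_i''$ is $O(\la^{21/5})$. This accounts for the middle term of \eqref{star}.

\emph{The terms $K_i'$.} Use frames tangent and normal to the geodesic from $y$ to $x$. The only non-zero entry of $\p_x\p_yd$ is the normal one, $-d^{-1}+O(d)$. By \eqref{Phi}, all entries of $\p_x\p_y(\Phi-d)$ are $O(d)$, and the tangential one is $\sigma\tilde\kappa^2d/4+O(d^2)$. Thus
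\[
\det\p_x\p_y\Phi=-\sigma\tilde\kappa^2/4+O(d),
\]
which stays away from zero for $m\le M$ and all $m'\le\infty$.

Hörmander's estimate \cite{Hor} says that an oscillatory integral operator on a surface with such a phase has norm $O(\la^{-1})$. The terms containing some $S_p$ therefore have total norm $O(\la^{2+3/2+1/4-1})=o(\la^3)$. The other terms are $m^{-2}m'^{-2}T_i^{mm'}$, with kernels
\[
T_i^{mm'}=(k_i\la)^4e^{-2\sqrt{-1}\,k_i\la\Phi}\big(\zeta\,\phi_i(2\Phi)b_mb_{m'}+O_{C^\infty}(\la^{-1})\big).
\]
Their norms are $O(\la^3)$ uniformly in $m'$. Moreover, $\limsup\la^{-3}\|T_i^{mm'}\|\le C$, where $C$ is independent of $m'$, $N$ and the windows. Indeed, after a fixed partition of unity $T^*T$ is pseudodifferential, and its norm is asymptotically the supremum of its symbol.

By symmetry, $T_i^{mm'}$ is microlocalized in both variables, up to norm $o(\la^3)$, to the compact set
\[
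A_i^{mm'}=\{(y',2k_i\p_{y'}\Phi(x,y')):\ (x,y')\in\supp\zeta,\ 2\Phi(x,y')\in\supp\phi_i\}.
\]
If $(y',-\rho\theta')\in A_i^{mm'}$, with $|\theta'|=1$ and $\rho>0$, then $\wt F^{mm'}_{(y',\theta')}(\ell')=\rho F_z(\ell_i)$ for some $\ell'$ with $2\ell'\in\supp\phi_i$. By \eqref{zeros} and compactness, we can make the windows so narrow that, for every $(m,m')$, no point lies in more than $j$ of the sets $A_i^{mm'}$.

For fixed $(m,m')$, choose symbols $a_i$ equal to one near these sets, with $\sum_ia_i^2\le j$. Then
\[
\sum_i|T_i^{mm'}(g,g)|\le C\la^3\sum_i\|\mathrm{Op}(a_i)g\|^2+o(\la^3)\|g\|^2\le(Cj+o(1))\la^3\|g\|^2 .
\]
Summing with the weights $m^{-2}m'^{-2}$, by dominated convergence, proves the lemma.
\end{proof}

The two lemmas concern fixed domains. The following category argument makes it unnecessary to track how their constants depend on the domain.

\begin{proposition}\label{generic}
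Outside a meagre set of domains $\Omega$, every domain isospectral to $\Omega$ matches $\Omega$.
\end{proposition}
\begin{proof}
Consider the countably many choices of a basic chart and of $N$, $k_i$, $\phi_i$, $\eta$, $C_0$ and $\la_0\in\mathbb N$, with $\supp\phi_i\subset(0,t_1)$. For each choice, let $\mathscr B$ be the set of $\Omega$ with the following two properties.
\begin{enumerate}
\item[(i)] We have $\supp\phi_i\subset(0,t_\Omega)$. There are $f_\la$ of the form in Lemma~\ref{lower}, with $\|f_\la\|\to1$ and $\sum_i|\cQ_i(f_\la)|\ge5C_0\la^3$ for large $\la$.
\item[(ii)] Some domain in the chart is isospectral to $\Omega$ and satisfies \eqref{star} for all $\la\ge\la_0$.
\end{enumerate}
Taking $N$ large in the two lemmas, we see that every exceptional $\Omega$ belongs to one of these sets. We show that each $\mathscr B$ is nowhere dense.

Suppose that $\mathscr B$ is dense in an open set $\mathscr U$. Take $\Omega\in\mathscr B\cap\mathscr U$ and $f_\la$ as in (i). For $r$ large, the graphs of $\la^{-r}f_\la$ eventually lie in $\mathscr U$. Approximate them within $O_{C^\infty}(\la^{-\infty})$ by $\Omega_\la\in\mathscr B$. Let $\wt\Omega_\la$ be given by (ii), and $g_\la$ by Proposition~\ref{response}.

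Put $P(s)=s^{r+1}\prod_i(s-|\xi_i|^2)^2$. Packets have width $\la^{-1/2}$ in phase space, so $\|P(\la^{-2}\Delta)f_\la\|=O(\la^{-1})$. By part (3) of that proposition, the same holds for $g_\la$. Hence $\|\Pi_\la g_\la\|=O(\la^{-1})$.

By part (2), the spectral measures of $g_\la$ for $\la^{-2}\wt\Delta$ have bounded moments and lose no mass to zero. They therefore concentrate on the finite set $\{|\xi_i|^2\}$. Applying (3) to a polynomial equal to one on this set gives $\limsup\|g_\la\|\le2$. Now \eqref{star} yields
\[
\sum_i|\wt\cQ_i(g_\la)|\le(4C_0+o(1))\la^3 ,
\]
which contradicts (i) and Proposition~\ref{response}(1).
\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{sec:proof}
Call $x\in\Sigma$ \emph{regular} if the principal curvatures satisfy $\kappa_1>\kappa_2$ and $d\kappa_1\wedge d\kappa_2\ne0$ at $x$. The finite values of $\sigma^{-1/2}$ form a closed countable set $\mathcal C\subset[1,\infty)$.

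\medskip
\noindent{\bf (1) Pointwise determination.}
We claim that, for all admissible $\Omega$ outside a meagre set, all $\wt\Omega$ isospectral to $\Omega$, and all regular $x\in\Sigma$, there are $\tilde x\in\wt\Sigma$, $c\in\mathcal C$ and an isometry $O:T_x\Sigma\to T_{\tilde x}\wt\Sigma$ with
\begin{equation}\label{three}
O^*\wt\II=c\,\II,\qquad O^*\nabla\wt\II=c\,\nabla\II .
\end{equation}

Failure of \eqref{three} at a regular point is stable under small changes of $x$ and $C^3$ small changes of both surfaces. We may therefore restrict $x$ to lie above a countable dense subset of the centre of a basic chart. It suffices to treat each of countably many classes $\mathscr B$ of the following kind:
\begin{itemize}
\item $\Omega$ lies in a fixed open set, and outside the meagre set of Proposition~\ref{generic};
\item $\Omega$ has an isospectral partner in a fixed subset $\mathscr W$ of a basic chart;
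\item at a specified regular point $x$, \eqref{three} fails for every surface in the $C^3$ closure of $\mathscr W$.
\end{itemize}

Suppose that $\mathscr B$ is dense near one of its elements $\Omega$. Let $j$ be large and even, and let $G\in C_c^\infty(T_x\Sigma)$ equal $|\cdot|^j$ near zero. Add $\la^{1-j}G(\la\,\cdot)$ to the graph function over $T_x\Sigma$. This perturbation tends to zero in $C^{j-2}$, so we can approximate the result within $O_{C^\infty}(\la^{-\infty})$ by $\Omega_\la\in\mathscr B$.

By Lemma~\ref{heat}, the graph functions $v_\la$ of the partners satisfy $\|v_\la\|_{H^s}\le C_s(1+\la^{s-j})$ for integers $s\geq0$. The inequality $\|f\|_\infty^2\le C\|f\|\|f\|_{H^2}$ gives
\begin{equation}\label{sup}
\|v_\la\|_{C^{j-2}}\le C,\qquad\|v_\la\|_{C^{j-1}}\le C\la^{1/2},\qquad\|v_\la\|_{C^{j+1}}\le C\la^2 .
\end{equation}
Pass to a subsequence along which $v_\la$ converges in $C^3$ and $|\nabla^jv_\la|^2dA$ converges weakly to a finite measure $\mu$.

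Fix a direction $\theta$ at $x$ with $\kappa(\theta)>0$. On $\Sigma_\la$, the $j$th Taylor coefficient of the corresponding function $F_z$ is $-\frac12\kappa(\theta)\la+O(1)$. Take $(\tilde x_\la,\tilde\theta_\la)$ and $m,m'$ as in \eqref{match}. By \eqref{F3},
\[
(\tilde\kappa,\tilde\kappa')(\tilde x_\la,\tilde\theta_\la)=c_\la(\kappa,\kappa')(\theta)+o(1),
\]
with $c_\la\in\mathcal C$ bounded. Lemma~\ref{jets}, the chain rule and \eqref{sup} now give $|\nabla^jv_\la(\tilde x_\la)|\ge c'\la$. By the last bound in \eqref{sup}, a comparable inequality holds on a disc of radius $c''/\la$. Hence every limit point of $\tilde x_\la$ is an atom of $\mu$.

There are only countably many atoms and countably many elements of $\mathcal C$. So there is one pair $(\tilde x,c)$ such that, on the limit surface,
\begin{equation}\label{curve}
c^{-1}(\tilde\kappa,\tilde\kappa')(\tilde x,\tilde\theta)=(\kappa,\kappa')(x,\theta)
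\end{equation}
has a solution $\tilde\theta$ for uncountably many $\theta$.

In a principal frame at $x$, the Codazzi equations give
\[
\kappa'=\theta_1(\p_1\kappa_1\,\theta_1^2+3\p_1\kappa_2\,\theta_2^2)+\theta_2(3\p_2\kappa_1\,\theta_1^2+\p_2\kappa_2\,\theta_2^2).
\]
In terms of $s=\kappa(\theta)$ this reads
\[
\kappa'=\pm\sqrt{s-\kappa_2}\,P_1(s)\pm\sqrt{\kappa_1-s}\,P_2(s),
\]
with affine functions $P_1,P_2$. Neither is zero, because $x$ is regular. The left side of \eqref{curve} has a representation of the same form; $\tilde x$ is not umbilic, since $s$ takes infinitely many values.

For some choice of signs, the two expressions agree on an interval. Square roots of distinct linear factors are linearly independent over polynomials. Hence the branch points agree, and the affine factors agree up to sign. This is \eqref{three} for the limit surface, a contradiction. The claim is proved.

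\medskip
\noindent{\bf (2) Global determination.}
We use a classifying map in the sense of Cartan. For generic $\Sigma$, almost every point is regular and
\[
I=(H,\Delta H,\dots,\Delta^4H):\Sigma\to\R^5
\]
is an embedding. This follows from multijet transversality \cite{GG}. Indeed, non-regular jets lie in a proper algebraic subset. The $1$-jet of $I$ is a submersive function of the jet of the surface, since its entries have independent top-order terms. Double points have codimension $5>4$, and rank drop has codimension $4>2$.

Let $\mathscr V$ be a dense $G_\delta$ set on which these properties and the claim in (1) hold. Let $\wt\Omega$ be isospectral to $\Omega\in\mathscr V$. The point $\tilde x$ in \eqref{three} is regular. Cover both regular sets by countably many open sets on which $(\kappa_1,\kappa_2)$ are coordinates. For two such sets and $c\in\mathcal C$, put
\[
T=(\tilde\kappa_1,\tilde\kappa_2)^{-1}\circ(c\kappa_1,c\kappa_2),
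\]
and let $A$ be the set where \eqref{three} holds with this $c$ and $\tilde x=T(x)$. Countably many such sets $A$ cover almost all of $\Sigma$.

On $A$ we have $dT=O$, so $T$ preserves the metric and multiplies $\II$ by $c$ there. At density points of $A$ these identities hold to infinite order. The Gauss curvature is non-zero almost everywhere on the regular set. Hence the Gauss equation forces $c=1$ whenever $A$ has positive area, and then $\wt I\circ T=I$ to infinite order at its density points.

Let $Z$ be the closed set of $\tilde x\in\wt\Sigma$ for which there are $x\in\Sigma$ and an isometry $O$ of the tangent planes with
\[
\wt I(\tilde x)=I(x),\qquad d\wt I\circ O=dI,\qquad O^*\wt\II=\II .
\]
Partition almost all of $\Sigma$ into measurable sets of density points of the sets $A$. Their images lie in $Z$ and have the same areas. They are disjoint because $I$ is injective. The area of the boundary is a heat invariant, so $Z$ has full measure and equals $\wt\Sigma$.

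It follows that $I^{-1}\circ\wt I:\wt\Sigma\to\Sigma$ is a smooth map preserving both fundamental forms. It is a covering of the connected surface $\Sigma$, and it has one sheet because the areas agree. By Bonnet's theorem it is the restriction of a Euclidean isometry. This completes the proof of Theorem~\ref{main}. \qed

\appendix
\section{Analytic smoothing}\label{appA}
We use dilation analyticity, an idea due to Aguilar and Combes \cite{AC}.

\begin{proof}[Proof of Proposition~\ref{smoothing}]
Let $\epsilon=A\la^{-1}\log\la$, with $A$ large. On the analytic surface $\Sigma_0$, a normalized eigenfunction of frequency $\mu$ extends to a fixed complex neighbourhood, where it is bounded by $C\langle\mu\rangle^{C_*}e^{C\mu|\im\zeta|}$ \cite{BdM}. For $\mu\le c_1\la$ and large $\la$, concavity gives $\mu\la^{-1}\log\la\le2c_1\log(e+\mu)$.

Choose $c_1$ small in terms of $A$ and sum the eigenfunction expansion. The smoothed function is then holomorphic in a neighbourhood of width any prescribed multiple of $\epsilon$, with bounded derivatives up to order ten.

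Near a given boundary point, the smoothed domain is $\{x_3>h(x)\}$, with $h(0)=0$ and $dh(0)=0$. The size of this neighbourhood and the bound for $\nabla^2h$, also in the shrinking complex strip, depend only on the chart. Flatten the boundary to obtain the metric $\mathsf g(x)=dx^2+(dx_3+dh)^2$. On a fixed smooth model domain that contains a half ball centred at zero, set
\[
\mathsf g_s=\mathrm{Id}+\chi_1((x,x_3)/t_1)\,(\mathsf g(sx)-\mathrm{Id}).
\]
Here $\chi_1$ is a cutoff equal to one on the ball of radius four, and $s$ lies in the rectangle $|\re s-1|\le\frac1{10}$, $-\epsilon\le\im s\le0$. Let $A_s$ be the corresponding Dirichlet Laplacians.

For real $s$, scaling and finite speed of propagation give $\cN(t,0,0)=s^{-4}\cN_s(t/s,0,0)$ for $0<t<t_1$. As in \eqref{inversion}, we obtain $\Theta_{\phi,k}(0)=J(s)+O(\la^{-\infty})$, where
\[
J(s)=\frac{s^6}{2\pi}\int_\Gamma\hat\phi_*(k-\om/s)G_s(\om)\,d\om,\qquad\Gamma=[k/2,2k]-i\epsilon k/8 .
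\]
Here $G_s(\om)$ is the value at $(0,0)$ of $-\p_{x_3}\p_{x_3'}$ applied to the kernel of $(i\p_\om)^{10}(A_s-\om^2)^{-1}$.

For real $s$ and $\om\in\Gamma$, the resolvent maps $L^2$ to $H^2$ with norm at most $C/\epsilon$, and to $H^1$ with norm at most $C/(\epsilon k)$. The second-order coefficients of $A_s-A_{\re s}$ are at most $Ct_1\epsilon$, with $C$ depending only on the chart. The first-order coefficients are $O(\epsilon)$. For $t_1$ small, the holomorphic Fredholm family $A_s-\om^2$ is therefore invertible on the whole rectangle, and elliptic regularity gives $G_s(\om)=O(\la^{C_*})$.

Thus $J$ is holomorphic and polynomially bounded in $\la$. On the lower side of the rectangle, $\im(\om/s)\ge\epsilon k/4$. With $t_0=\min\supp\phi$, this gives $J=O(\la^{C_*-At_0/8})$ there. Integrate $J(s)\sqrt{\la/\pi}\,e^{-\la(s-1)^2}$ around the rectangle. The vertical sides are negligible, so
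\[
\Theta_{\phi,k}(0)=O(\la^{C_*-At_0/8}),
\]
uniformly in the boundary point. Taking $A$ large and using \eqref{WTheta} finishes the proof.
\end{proof}

\section{Gliding rays and chains of chords}\label{appB}
We quote the gliding parametrix for a fixed smooth domain, in its form invariant under time translation. It rests on Melrose's normal form \cite{M76}. See \cite{AM,Esk} for the parametrix and \cite{MT} for the Dirichlet-to-Neumann map.

\begin{theorem}\label{MT}
Let $z_0\in S^*\Sigma$ with $\kappa(z_0)>0$. Near $z_0$ there are canonical coordinates with momenta $(a,\beta)$ and a generating function $\Psi(x,a,\beta)$, with $\xi=\p_x\Psi$, such that the following hold. The function $a$ is a positive multiple of $1-|\xi|^2$, and the billiard map is the time-one flow of $-\frac43a^{3/2}$. Microlocally near this ray, for small $t$ and positive frequencies, $\cN$ equals
\[
\int e^{i\om(t-\Psi(x,a,\beta)+\Psi(y,a,\beta))}\,\om^{8/3}\,b\;\frac{\Ai'}{\Ai}\big(-\om^{2/3}(a-i0)\big)\,da\,d\beta\,d\om
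\]
modulo a pseudolocal operator. Here $b(x,y,a,\beta,\om)$ is a symbol of order zero.
\end{theorem}

The length expansion below is modelled on \cite{MM}, and the Poisson summation over Airy zeros on \cite{ILLP}.

\begin{proof}[Proof of Proposition~\ref{gliding}]
By Lemma~\ref{rays}, all short rays from $y$ to $x$ stay in a neighbourhood where Theorem~\ref{MT} applies.

(1) The function $d^{-1}(\Psi(x,a,\beta)-\Psi(y,a,\beta))$ is smooth in $(y,w,d,a,\beta)$. At $d=0$ it equals $\xi\cdot w$ on a level curve of $a$, so it has a non-degenerate maximum in $\beta$. Denote the critical value by $\Sigma_1(y,w,d,a)$ and put $S=d\,\Sigma_1$. Then $\Sigma_1=1$ at $a=0$, and $\p_a\Sigma_1<0$.

Paths with $m$ chords correspond to critical points of $S+\frac43ma^{3/2}$. The critical value is the length, since the two have the same differential and vanish as $d\to0$. Substitute $a=m^{-2}d^2q^2$. The critical point equation becomes $2q=-\p_a\Sigma_1$, which has a unique solution, smooth in $(y,w,d,m^{-2}d^2)$. This gives (1).

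(2) Stationary phase in $\beta$ gives, with a new symbol $b$,
\[
M_\om=\om^{13/6}\int e^{-i\om S}\,b\;\frac{\Ai'}{\Ai}\big(-\om^{2/3}(a-i0)\big)\,da+O(\om^{-\infty}).
\]
The same integral with $a+i0$ is $O(\om^{-\infty})$. To see this, take almost analytic extensions to $\im a>0$. There the exponential is at most $e^{-c\om\im a}$, and the Airy quotient is holomorphic and $O(\om^{C}/\im a)$. Subtracting the two integrals, we obtain
\[
M_\om=\om^{3/2}\sum_p\big(b\,e^{-i\om S}\big)\big|_{a=\om^{-2/3}z_p}+O(\om^{-\infty}),
\]
where $-z_p$ are the zeros of $\Ai$ and a constant has been absorbed in $b$.

Split the sum smoothly at $a\sim\om^{-1/2}$. The lower part has $O(\om^{1/4})$ terms and is the second sum in \eqref{Mom}. The zeros satisfy $\frac43z_p^{3/2}+\frac\pi2+R(z_p)=2\pi p$, with $R$ a symbol of order $-3/2$. Poisson summation turns the upper part into a sum over $m\in\mathbb Z$ of integrals
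\[
\om^{5/2}\int e^{-i\om(S+\frac43ma^{3/2})}e^{-imR(\om^{2/3}a)}\sqrt a\;\tilde b\,da ,
\]
where $\tilde b$ is supported in $a\gtrsim\om^{-1/2}$ and stays bounded under $a\p_a$, $\om\p_\om$, $\p_x$ and $\p_y$.

Decompose dyadically in $a$. Unless $m>0$ and $m\sqrt a\asymp1$, each integration by parts gains the factor $(\om a(1+|m|\sqrt a))^{-1}$. These pieces sum to $O(\om^{-\infty})$.

In the remaining pieces $m=O(\om^{1/4})$, and $mR=O(m^4/\om)$ is a bounded symbol. Put $a=\alpha/m^2$ and remove the factor $e^{-i\om d}$. The phase becomes $\om/m^2$ times a function that is bounded in $C^\infty$ and has a uniformly non-degenerate critical point. Stationary phase gives the size $\om^{5/2}m^{-3}(\om/m^2)^{-1/2}=\om^2m^{-2}$, with the stated uniformity.

Finally, the term $m=1$ is the geometric optics term of a single transversal chord, so its principal symbol does not vanish.
\end{proof}

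\begin{proof}[Proof of Lemma~\ref{jets}]
The number $\p_\ell^jF_z^{mm'}(0)$ is a polynomial of degree at most $j$ in $(m^{-2},m'^{-2})$. By interpolation, it suffices to treat $m,m'\le j+1$.

Consider a polygon with vertices above the points $e(s_iw+e^2t_iw^\perp)\in T_y\Sigma$, where $0=s_0<\dots<s_m=1$ and $t_0=t_m=0$. Put $\epsilon=e^2$. The heights of the vertices are $\epsilon q_i$, where
\[
q_i=Q(s_iw+\epsilon t_iw^\perp),\qquad Q=h_2+eh_3+\dots+e^{j-2}h_j+O(e^{j-1}).
\]
With $\delta$ denoting consecutive differences, the length is $eB$, where
\[
B=\sum_i\big((\delta s_i)^2+\epsilon(\delta q_i)^2+\epsilon^2(\delta t_i)^2\big)^{1/2}.
\]
Treat $\epsilon$ and $Q$ as independent variables. The equations $\epsilon^{-1}\p_sB=0$ and $\epsilon^{-2}\p_tB=0$ are smooth at $\epsilon=0$.

At $\epsilon=0$ and $Q=h_2$, the first is the critical point equation of $-\frac{\kappa^2}{24}\sum(\delta s_i)^3$. The second is affine in $t$, with the Hessian of $\sum(\delta t_i)^2/(2\delta s_i)$ as its matrix. The system is thus non-degenerate at $s_i=i/m$, and its solution is smooth in $(\epsilon,Q,w)$. Both $B-1$ and the difference between the initial tangential velocity and $w$ are $\epsilon$ times smooth functions.

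A second application of the implicit function theorem gives
\[
F_z^{mm'}(\ell)=1+\ell^2\mathcal R(\theta,\ell^2,h_2,\ell h_3,\dots,\ell^{j-2}h_j)+O(\ell^{j+1}),
\]
with $\mathcal R$ smooth. The coefficient of $\ell^j$ is therefore a polynomial in $h_3,\dots,h_j$ of weight at most $j-2$, where $h_l$ has weight $l-2$. Its coefficients are smooth in $(\theta,h_2)$. For $j\ge6$ it is affine in $(h_{j-1},h_j)$, which proves the lemma.
\end{proof}

\end{document}
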